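\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}\def\P{\mathbb P}
\def\F{\mathcal F}\def\En{\mathcal E}\def\A{\mathcal A}\def\X{\mathcal X}
\def\Lv{\mathcal L}\def\Dr{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\title[Mixing for compressible fluids]{Exponential mixing for the compressible Navier--Stokes equations: weak solutions at low Mach number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}: We prove that the barotropic compressible Navier--Stokes equations, stirred by bounded random kicks, have a unique stationary law and are exponentially mixing. The Reynolds number is arbitrary and the Mach number is small but fixed. The fluid fills a square or a thin three-dimensional box. The kicks are divergence free and need to be non degenerate on finitely many modes only.

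\noindent The theorem applies to all finite energy weak solutions, with large data and vacuum, although these are not known to be unique and need not form a Markov process. The rate is uniform in the Mach number $\eps$, and the stationary law is within $O(\eps)$ of the incompressible one.

\section*{Introduction}

The ergodic theory of randomly forced incompressible fluids in two dimensions is well developed. Uniqueness of the stationary measure and exponential mixing are known at every Reynolds number; see \cite{BKL}, \cite{EMS}, \cite{HM}, \cite{KS} and the book \cite{KSbook}. Thin three-dimensional domains are treated in \cite{CK}.

For compressible fluids, the available results concern existence. Stationary weak solutions of the stochastic system are constructed in \cite{BFHM}, and invariant measures in one space dimension in \cite{CGT}. In \cite{FFH}, stationary statistical solutions are attached to bounded trajectories of open systems, with a view to the ergodic hypothesis. These works leave open whether the long time statistics depend on the initial state, or on the choice of a weak solution. To our knowledge, this has not been decided for a compressible flow in dimension at least two at large Reynolds number.

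We answer the question when the Mach number is small. There is then exactly one stationary law. It is carried by regular states without vacuum, it attracts every weak solution, and it gives the almost sure limit of time averages. This does not follow from the incompressible limit, which compares solutions only up to an error depending on the Mach number.

Three difficulties have to be overcome. First, weak solutions may not be unique, so we cannot change the noise of a given solution and solve again. We therefore leave that solution untouched and steer an auxiliary \emph{strong} solution towards it. Their distance is measured by the relative energy of \cite{FJN}, which requires only one of them to be regular. Second, the density is not smoothed, and we must extract its damping from the pressure. Third, the velocity gradient is much larger than the viscous damping of long sound waves, and the noise does not act on these waves. We show that their energy exchange with the main flow is a time derivative up to a small error.

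Several tools are borrowed. Matching the low modes by a maximal coupling of the kicks is due to Kuksin and Shirikyan \cite{KS}. Controlled auxiliary processes are used by Hairer \cite{H} and Odasso \cite{O}; the latter points out the benefit of a Foias--Prodi estimate involving bounds on one solution only. The truncated distance of Section 2 comes from \cite{HM}. The pressure multiplier is that of Lions \cite{L}, and it was used to obtain absorbing sets in \cite{FP}. The acoustic cancellation is a quantitative form of the one found by Lions and Masmoudi \cite{LM}. The estimates for strong solutions follow \cite{KM} and \cite{MN}; see \cite{HL} for global regularity of slightly compressible planar flows.

We do not treat Mach numbers of order one, nor unbounded noise. In those cases the auxiliary strong solution is not known to exist for all times.

Section 1 gathers notation and known results. Section 2 contains a coupling criterion for sequences which are not Markov (Theorem \ref{ThCrt}). In Section 3 we prove the main result (Theorem \ref{ThMain}), and in Section 4 we apply it to thin domains (Theorem \ref{ThThin}).

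\section{Preliminaries}

\subsection{Function spaces}

Let $d\in\{2,3\}$. We work on $\T=(\R/2\pi\mathbb Z)^d$ with the Lebesgue measure normalized to mass one. Scalar unknowns are even in each variable. For vector unknowns, $u_i$ is odd in $x_i$ and even in the other variables. As in \cite{BFHM}, this encodes the complete slip condition on the boundary of $(0,\pi)^d$. When $d=3$, we also fix $h$ with $1/h\in\mathbb N^*$ and require $2\pi h$-periodicity in $x_3$, so that the container is $(0,\pi)^2\times(0,\pi h)$. These symmetries are understood everywhere. They force vector fields to have zero mean.

We write $|\cdot|_p$ for the norm of $L^p(\T)$ and, for $f$ of zero mean, $\|f\|_k=|\nabla^kf|_2$. Thus $\|f\|_k\le\|f\|_{k+1}$. Let $\Pi$ be the Leray projection, $Q=I-\Pi$, and let $P_N$ be the projection on the Fourier modes $|k|\le N$. We set $\Pi_N=\Pi P_N$ and denote its range by $H_N$.

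The adiabatic exponent satisfies
$$\gamma>1\ \text{ if } d=2,\qquad \gamma>5/3\ \text{ if } d=3.$$
We can then fix $a$ such that
\begin{equation}\label{expo}
\frac d2<a\le\min(\gamma,2),\qquad \alpha:=\frac{1-1/a}{\gamma-1}<\frac12 .
\end{equation}
Define $n$ by $1/a+2/n=1$. Then $H^1(\T)\subset L^{n_1}(\T)$ for some $n_1>n$.

\subsection{Weak solutions and relative energy}

Let $\nu>0$, $\lambda\ge0$ and $\Lv=\nu\Delta+\lambda\nabla\dv$. For a Mach number $\eps\in(0,1]$, the unforced equations are
\begin{equation}\label{CNS}
\left\{\begin{array}{l}
\partial_t\rho+\dv(\rho u)=0,\\[2pt]
\partial_t(\rho u)+\dv(\rho u\otimes u)+\eps^{-2}\nabla p(\rho)=\Lv u,\qquad p(\rho)=\rho^\gamma/\gamma .
\end{array}\right.
\end{equation}
Their incompressible counterpart is
\begin{equation}\label{INS}
\partial_tV+V\cdot\nabla V+\nabla P=\nu\Delta V,\qquad \dv V=0,\qquad \textstyle\int P=0 .
\end{equation}
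Set $\Psi=p/(\gamma-1)$ and $\Psi(\rho|r)=\Psi(\rho)-\Psi(r)-\Psi'(r)(\rho-r)$. The phase space $\X$ consists of the pairs $X=(\rho,m)$ with $\rho\ge0$, $\int\rho=1$, $m=0$ where $\rho=0$, and
$$\En(X)=\int\frac{|m|^2}{2\rho}+\eps^{-2}\Psi(\rho|1)<\infty .$$
It carries the distance $\operatorname{dist}(X,X')=\eps^{-1}|\rho-\rho'|_1+|m-m'|_1$.

A \emph{weak solution} of \eqref{CNS} on $[0,T]$ is a path $X=(\rho,m)$ in $\X$ with the following properties. The density is continuous in $L^1$, the momentum is weakly continuous in $L^1$, and $m=\rho u$ with $u\in L^2(0,T;H^1)$. Equations \eqref{CNS} hold in the sense of distributions, and so does
\begin{equation}\label{renorm}
\partial_t\tau(\rho)+\dv(\tau(\rho)u)+(\rho\tau'(\rho)-\tau(\rho))\dv u=0
\end{equation}
for every smooth $\tau$ which is constant near infinity. Finally, for $s=0$ and for almost every $s$, and for all $t\ge s$,
\begin{equation}\label{energy}
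\En(X(t))+\int_s^t\big(\nu|\nabla u|_2^2+\lambda|\dv u|_2^2\big)\le\En(X(s)).
\end{equation}
These are the finite energy solutions of Lions and Feireisl; see \cite{L}, \cite{FNP}, \cite{F} for their construction.

A \emph{regular state} is a pair $Z=(\sigma,U)\in H^4$ of zero mean such that $r=1+\eps\sigma$ takes its values in $[1/2,2]$. We identify it with $(r,rU)\in\X$. We use the classical local theory (see \cite{MN}): data in $H^4$ with positive density generate a unique strong solution, with $Z\in C_tH^4\cap C^1_tH^2$ and $U\in L^2_tH^5$, which continues as long as $\|Z\|_4$ and $|1/r|_\infty$ stay bounded. Strong solutions are weak solutions.

The relative energy of $X\in\X$ with respect to a regular state $Z$ is
$$\En(X|Z)=\int\frac{|m-\rho U|^2}{2\rho}+\eps^{-2}\Psi(\rho|r).$$
Uniformly in $r\in[1/2,2]$, we have
\begin{equation}\label{Psi}
\Psi(\rho|r)\asymp(\rho-r)^2\ \text{ for }\rho\le3,\qquad \Psi(\rho|r)\asymp\rho^\gamma\ \text{ for }\rho>3 .
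\end{equation}
With $E=\En(X|Z)$, this and H\"older's inequality give
\begin{gather}
E\le C\big(\En(X)+\|Z\|_2^2\big),\qquad \En(X)\le C\big(E+\|Z\|_2^2\big),\label{tri}\\
|\rho-r|_a\le C\big(\eps E^{1/2}+(\eps^2E)^{1/a}\big),\qquad |m-\rho U|_1\le(2E)^{1/2},\label{La}\\
|\rho|_a\le\Big(\int\rho^\gamma\Big)^\alpha\le C\big(1+\eps^2\En(X)\big)^\alpha.\label{rhoa}
\end{gather}

A \emph{reference flow of size $M$} is a path of regular states $Z\in C_tH^4\cap C^1_tH^2$ with $\|Z(t)\|_4\le M$, of one of two types.
\begin{itemize}
\item Type $\chi=0$: $(r,U)$ solves \eqref{CNS}. We then put $P=0$.
\item Type $\chi=1$: $r=1$ and $U$ solves \eqref{INS}, with $\|P\|_3+\|\partial_tP\|_1\le M$.
\end{itemize}
In both cases
\begin{equation}\label{ref}
\partial_tr+\dv(rU)=0,\qquad \partial_tU+U\cdot\nabla U+\eps^{-1}r^{\gamma-2}\nabla\sigma+\nabla P=r^{-1}\Lv U .
\end{equation}
Given a weak solution $X$ and a reference flow $Z$, we write $E(t)=\En(X(t)|Z(t))$ and
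$$w=u-U,\qquad j=m-\rho U=\rho w,\qquad \theta=\frac{\rho-r}\eps,\qquad \Theta=\frac{p(\rho)-p(r)}\eps .$$
After substitution of \eqref{ref}, the relative energy inequality of \cite{FJN} reads as follows. For the same $s,t$ as in \eqref{energy},
\begin{multline}\label{REI}
E(t)+\nu\int_s^t|\nabla w|_2^2\le E(s)-\int_s^t\!\!\int\rho\,w\cdot(w\cdot\nabla U)\\
+\int_s^t\!\!\int\Big(j\cdot\nabla P-\frac{\gamma-1}{\eps^2}\Psi(\rho|r)\dv U-\frac{\eps\theta}r\,\Lv U\cdot w\Big).
\end{multline}
It results from \eqref{energy} by testing the momentum equation with $U$ and the continuity equation with $|U|^2/2-\eps^{-2}\Psi'(r)$.

\subsection{Laws and couplings}

The law of a random variable $X$ is denoted by $\Dr(X)$. We write $\|\cdot\|_{var}$ for the total variation distance. For laws on $\X$, $\|\mu-\mu'\|_*$ is the supremum of $|\int f\,d\mu-\int f\,d\mu'|$ over the $1$-Lipschitz functions $f$ with $|f|\le1$.

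Let $\eta$ have law $\ell$ on a separable Banach space, and let $\ell_\xi$ be the law of $\eta+\xi$. We use maximal couplings in the following form (see \cite[Section 1.2]{KSbook}). If $\upsilon$ is uniform on $[0,1]$ and independent of $\eta$, there is a jointly measurable map $\eta'=\eta'(\xi,\eta,\upsilon)$ such that, for every $\xi$,
\begin{equation}\label{maxc}
\Dr(\eta')=\ell,\qquad \P(\eta'\ne\eta+\xi)=\|\ell_\xi-\ell\|_{var}.
\end{equation}

\section{A criterion without the Markov property}

\subsection{Statement}

Let $(X_k)_{k\ge0}$ and $(\eta_k)_{k\ge1}$ be adapted to a filtration $(\F_k)$. Assume that $\eta_{k+1}$ has law $\ell$ and is independent of $\F_k$. Let $\A$ be a compact metric space and let $\Phi:\A\times\operatorname{supp}\ell\to\A$ be continuous. A \emph{$\Phi$-chain} is a sequence $Z_{k+1}=\Phi(Z_k,\eta'_{k+1})$, where the $\eta_k'$ are i.i.d.\ of law $\ell$ and independent of $Z_0$. Let $D(x,z)\ge0$ be a measurable function. We assume that the following hold almost surely, for all $k\ge0$ and $z\in\A$.

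\smallskip
\noindent{\bf A1} {\it $D(X_k,z)\le C_0$.}

\smallskip
\noindent{\bf A2} {\it There are constants $\delta>0$, $q<1$, $\beta\ge0$ and a measurable map $\xi(x,z)$ with the following property. If $D(X_k,z)\le\delta$, then $\xi=\xi(X_k,z)$ satisfies $\|\ell_\xi-\ell\|_{var}\le C_0D(X_k,z)$, and
$$D\big(X_{k+1},\Phi(z,\eta_{k+1}+\xi)\big)\le qD(X_k,z)+\beta\quad\text{whenever }\eta_{k+1}+\xi\in\operatorname{supp}\ell .$$}

\noindent{\bf A3} {\it For every $\delta'>0$ there are a deterministic integer $l$ and a set $\Gamma$ with $\ell(\Gamma)>0$, independent of $k$ and $z$, with the following property. If $\eta_{k+1},\dots,\eta_{k+l}\in\Gamma$, and $z'$ is obtained from $z$ by applying $\Phi$ with these $l$ kicks, then $D(X_{k+l},z')<\delta'$.}

\begin{Theorem}\label{ThCrt}
Assume {\bf A1}--{\bf A3}. For any law on $\A$, there is a $\Phi$-chain with this initial law, defined on an extension of the probability space, such that
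$$\E\,D(X_k,Z_k)\le C(e^{-ck}+\beta),\qquad k\ge0 .$$
The constants $C,c>0$ depend only on $C_0$, $\delta$, $q$ and on the numbers $l$, $\ell(\Gamma)$ in {\bf A3}.
\end{Theorem}

\subsection{Construction of the chain}

Choose $\delta'\le\delta$ such that $q'=q+C_0\delta'<1$. Adjoin to the probability space a variable $Z_0$ with the given law and uniform variables $\upsilon_k$, independent of each other and of everything else. Enlarge $\F_k$ by $Z_0,\upsilon_1,\dots,\upsilon_k$. Once $Z_k$ is defined, put
$$d_k=\min\big(1,D(X_k,Z_k)/\delta'\big).$$
If $d_k=1$, take $\eta'_{k+1}=\eta_{k+1}$. If $d_k<1$, take $\eta'_{k+1}=\eta'(\xi(X_k,Z_k),\eta_{k+1},\upsilon_{k+1})$ as in \eqref{maxc}. In both cases the conditional law of $\eta'_{k+1}$ given $\F_k$ is $\ell$. Hence $Z_{k+1}=\Phi(Z_k,\eta'_{k+1})$ defines a $\Phi$-chain.

\subsection{Conclusion}

Let $\beta'=\beta/\delta'$. On $\{d_k<1\}$ the coupling fails with conditional probability at most $C_0\delta'd_k$. Thus {\bf A2} gives
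\begin{equation}\label{step}
\E(d_{k+1}|\F_k)\le q'd_k+\beta'\quad\text{on }\{d_k<1\}.
\end{equation}
In particular $\E(d_{k+1}|\F_k)\le d_k+\beta'$ everywhere.

Take $l,\Gamma$ from {\bf A3} and let $\varsigma$ be the first $i\ge k$ with $d_i<1$. Before $\varsigma$ both sequences receive the same kicks. So $\eta_{k+1},\dots,\eta_{k+l}\in\Gamma$ forces $\varsigma\le k+l$, and $\P(\varsigma\le k+l\,|\,\F_k)\ge p_0:=\ell(\Gamma)^l$. We apply \eqref{step} at time $\varsigma$ and the weaker inequality at later times. Treating $\{d_k<1\}$ and $\{d_k=1\}$ separately, we find
$$\E(d_{k+l+1}|\F_k)\le\big(1-p_0(1-q')\big)d_k+(l+1)\beta' .$$
By iteration, $\E d_k\le C(e^{-ck}+\beta)$. Finally $D(X_k,Z_k)\le\max(C_0,\delta')d_k$ by {\bf A1}. \qed

\section{The compressible Navier--Stokes equations}

\subsection{Setting and main result}

We add the force $\rho\sum_{k\ge0}\eta_{k+1}(x)\,\delta(t-k)$ to the momentum equation in \eqref{CNS}. The velocity thus jumps by $\eta_{k+1}$ at time $k$. We denote by $X_k=(\rho_k,m_k)$ the state just before this jump.

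More precisely, a \emph{random solution} is a sequence $(X_k)_{k\ge0}$ in $\X$, adapted together with $(\eta_k)$ to a filtration $(\F_k)$, such that
\begin{itemize}
\item $\eta_{k+1}$ has law $\ell$ and is independent of $\F_k$;
\item almost surely, some weak solution of \eqref{CNS} on $[0,1]$ starts at $(\rho_k,m_k+\rho_k\eta_{k+1})$ and ends at $X_{k+1}$.
\end{itemize}
The choice among weak solutions may depend on the whole past and on extra randomness. Our assumptions on the noise are the following.

\smallskip
\noindent{\bf H0} {\it The kicks are divergence free, $\|\eta_k\|_4\le B$ almost surely, and $\P(\|\eta_k\|_4\le\kappa)>0$ for every $\kappa>0$.}

\smallskip
\noindent{\bf H1} {\it There is $C$ such that $\|\ell_\xi-\ell\|_{var}\le C|\xi|_2$ for all $\xi\in H_N$.}

\begin{Remark}
Let $(e_i)$ be an orthonormal basis of Stokes eigenfunctions and let $\eta=\sum b_i\zeta_ie_i$, where $\sum b_i^2\|e_i\|_4^2\le B^2$. Assume that the $\zeta_i$ are independent, with Lipschitz densities supported in $[-1,1]$ and positive at $0$. Then {\bf H0} holds, and {\bf H1} holds if $b_i\ne0$ whenever $e_i\in H_N$. If no $b_i$ vanishes, the same noise is admissible for every viscosity.
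\end{Remark}

Define $K_0$ by $K_0=e^{-\nu/2}(K_0+B)+1$. We need one property of \eqref{INS}.

\smallskip
\noindent{\bf H2} {\it If $V_0$ is divergence free and $\|V_0\|_1\le K_0+B$, then \eqref{INS} has a strong solution on $[0,1]$ starting at $V_0$, and $\|V(t)\|_1\le e^{-\nu t/2}\|V_0\|_1$.}

\smallskip
\noindent When $d=2$, {\bf H2} holds for all $\nu$ and $B$, by the enstrophy balance. The case $d=3$ is considered in Section 4.

\begin{Theorem}\label{ThMain}
Let $\nu>0$, $\lambda\ge0$ and $B>0$ be arbitrary. Let $d=2$ and $\gamma>1$, or let $d=3$, $\gamma>5/3$ and assume {\bf H2}. There are $N$ and $\eps_0>0$, depending only on $\nu,\lambda,\gamma,B$, such that, under {\bf H0} and {\bf H1}, for each $\eps\le\eps_0$ there is a law $\mu_\eps$ on $\X$ with the following properties.
\begin{enumerate}
\item It is the law of a stationary random solution. It is carried by regular states with $\|Z\|_4\le C$ and $|r-1|_2\le C\eps^2$.
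\item Every random solution with $\En(X_0)\le K$ almost surely satisfies
$$\|\Dr(X_k)-\mu_\eps\|_*\le C_Ke^{-ck},\qquad k\ge0 .$$
\item For every random solution, $\Dr(X_k)\to\mu_\eps$ weakly and, for every bounded Lipschitz $f$,
$$\frac1k\sum_{i<k}f(X_i)\longrightarrow\int f\,d\mu_\eps\quad\text{almost surely}.$$
In particular, $\mu_\eps$ is the only stationary law.
\item Let $\mu_0$ be a stationary measure of the kicked equation \eqref{INS} on the ball $\|V\|_1\le K_0$, viewed on $\X$ through $V\mapsto(1,V)$. Then $\|\mu_\eps-\mu_0\|_*\le C\eps$.
\end{enumerate}
The constants $c>0$, $C$ and $C_K$ depend neither on $\eps$ nor on the solution.
\end{Theorem}

The proof occupies the rest of this section. Constants may depend on $\nu,\lambda,\gamma$, but never on $\eps$.

\subsection{Energy estimates and dissipation}

Let $X$ be a weak solution and $Z$ a reference flow of size $M$ on $[0,T]$, $T\le1$. Subtracting \eqref{ref} from \eqref{CNS} gives
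\begin{gather}
\eps\partial_t\theta+\eps\dv(\theta U)+\dv j=0,\label{eqth}\\
\partial_tj+\dv(j\otimes u)+j\cdot\nabla U+\eps^{-1}\nabla\Theta=\Lv w+\theta g+\rho\nabla P,\label{eqj}
\end{gather}
where $g=r^{\gamma-2}\nabla\sigma-\eps r^{-1}\Lv U$ and $\dv(j\otimes u)=\sum_k\partial_k(ju_k)$. For a scalar $f\in C_tH^3\cap C^1_tH^1$, equation \eqref{eqth} yields
\begin{equation}\label{grad}
\int_s^t\!\!\int j\cdot\nabla f=\eps\Big[\int\theta f\Big]_s^t-\eps\int_s^t\!\!\int\theta\,(\partial_tf+U\cdot\nabla f).
\end{equation}
We put
$$\bar E=\sup_{[0,T]}E,\qquad I=\int_0^T|\nabla w|_2^2 .$$
Suppose that $E(0)\le1$. By \eqref{tri} and \eqref{energy}, $\bar E\le C(M)$. Note also that $\Theta-\theta=\eps^{-1}(\gamma-1)\Psi(\rho|r)+(p'(r)-1)\theta$. Hence, by \eqref{La},
\begin{equation}\label{basic}
|\theta|_a+|j|_1\le CE^{1/2},\qquad |\rho-1|_a\le C\eps,\qquad |\Theta-\theta|_1\le C\eps E^{1/2},
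\end{equation}
with $C=C(M)$.

\begin{Lemma}[Stability]\label{lemStab}
If $E(0)\le1$, then $\bar E+I\le C(M)\,(E(0)+\chi\eps^2)$.
\end{Lemma}

\begin{proof}
By \eqref{grad} and \eqref{basic},
\begin{equation}\label{Pterm}
\Big|\int_s^t\!\!\int j\cdot\nabla P\Big|\le C\chi\eps\bar E^{1/2},\qquad \Big|\int\frac{\eps\theta}r\Lv U\cdot w\Big|\le C\eps E^{1/2}|\nabla w|_2 .
\end{equation}
The two other space integrals on the right of \eqref{REI} are at most $CE$. Young's and Gronwall's inequalities give $\bar E+I\le C(E(0)+\chi\eps\bar E^{1/2})$, and the claim follows.
\end{proof}

The next lemma shows that viscosity controls the potential energy as well.

\begin{Lemma}[Damping of the density]\label{lemPress}
Let $T=1$.
\begin{enumerate}
\item If $E(0)\le1$, then $\int_0^1E\le C(M)\,(I+\eps\bar E+\chi\eps\bar E^{1/2})$.
\item If $Z=0$, then $\int_0^1E\le C(1+\eps^2\bar E)^\alpha I+C\eps\bar E$, whatever the value of $E(0)$.
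\end{enumerate}
\end{Lemma}

\begin{proof}
Let $G=\sup_t|\rho|_a\ge1$. It is bounded by $C(M)$ in case (1) and by \eqref{rhoa} in case (2). The kinetic part of $E$ is at most $G|w|_n^2\le CG|\nabla w|_2^2$. It remains to bound the potential part, which we call $E_p$.

Take a smooth nondecreasing $\tau$, constant near infinity, with $\tau(\rho)\le\rho$ and $\tau(\rho)=\rho$ on $[0,3]$. Let $R=\nabla\Delta^{-1}$, extended by zero on constants, and set
$$b=\frac{\tau(\rho)-r}\eps,\qquad \bar b=\int b,\qquad \varphi=\eps Rb,\qquad \omega=\rho\tau'(\rho)-\tau(\rho).$$
By \eqref{Psi},
$$\int\Theta b\ge cE_p,\qquad |b|_2^2\le CE_p,\qquad |\omega|\le C\eps|b|\le C .$$
We test \eqref{eqj} with $\varphi$ and obtain
\begin{multline}\label{mult}
\int_0^1\!\!\int\Theta(b-\bar b)=\Big[\int j\cdot\varphi\Big]_0^1-\int_0^1\!\!\int j\cdot(\partial_t\varphi+u\cdot\nabla\varphi)\\
+\int_0^1\!\!\int(j\cdot\nabla U-\Lv w-\theta g-\rho\nabla P)\cdot\varphi .
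\end{multline}
To justify this, convolve $b$ in space. The bounds below allow us to pass to the limit on the right. On the left, $b$ is bounded and $\Theta$ is integrable.

By \eqref{renorm} and \eqref{ref}, $\partial_t\varphi+u\cdot\nabla\varphi=F_1+F_2$, where
\begin{align*}
F_1&=w\cdot\nabla\varphi-R\dv(\tau(\rho)w)-R(\omega\dv w),\\
F_2&=U\cdot\nabla\varphi-R\dv(\eps bU)-R(\omega\dv U).
\end{align*}
The operators $\nabla R$ and $R\dv$ are bounded on $L^p$ for $1<p<\infty$, and $R$ maps $L^2$ to $L^n$. In particular $|\nabla\varphi|_p\le C_p$ for all finite $p$. Using $H^1\subset L^{n_1}$, we get
$$|F_1|_n\le C|\nabla w|_2,\qquad |F_2|_2\le C\eps E^{1/2},\qquad |F_2|_n\le C .$$
Hence $|\int j\cdot F_1|\le CG|\nabla w|_2^2$. In case (2), $F_2=0$. In case (1), we write $\rho=r+\eps\theta$ and find
$$\Big|\int j\cdot F_2\Big|\le2|w|_2|F_2|_2+\eps|\theta|_a|w|_n|F_2|_n\le C\eps E^{1/2}|\nabla w|_2 .$$
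The term $\int\Lv w\cdot\varphi$ obeys this last bound in both cases. Next, $|\varphi|_n\le C\min(1,\eps\bar E^{1/2})$, so in both cases
$$\int|j||\varphi|\le(2\bar EG)^{1/2}|\varphi|_n\le C\eps\bar E .$$
This handles the boundary terms and the term $j\cdot\nabla U$. The terms with $g$ and $P$ vanish in case (2). In case (1) they are at most $C\eps\bar E+C\chi\eps\bar E^{1/2}$.

Finally, since $\int\rho=\int r$, we have $-C\eps E\le\bar b\le0$. By convexity, $\int\Theta\ge\int(p'(r)-1)\theta$. So $-\bar b\int\Theta$ is nonnegative in case (2), and is at least $-C\eps E$ in case (1). We insert these bounds in \eqref{mult} and use $\eps(\bar EI)^{1/2}\le I+\eps\bar E$.
\end{proof}

\begin{Lemma}[The Lyapunov structure]\label{lemLyap}
There is $c>0$ such that, for $\eps$ small, every weak solution on $[0,1]$ satisfies
$$\En(X(1))^{1/2}\le y-c\,y\,(1+y)^{-2\alpha},\qquad y=\En(X(0))^{1/2}.$$
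\end{Lemma}

\begin{proof}
Take $Z=0$. By \eqref{energy}, $\bar E=E(0)$, $E(1)\le\int_0^1E$ and $\nu I\le E(0)-E(1)$. Lemma \ref{lemPress}(2) gives, when $C\eps\le1/2$,
$$E(1)\le C(1+E(0))^\alpha\,(E(0)-E(1))+E(0)/2 .$$
Thus $E(0)-E(1)\ge cE(0)(1+E(0))^{-\alpha}$. We divide by $E(0)^{1/2}+E(1)^{1/2}\le2y$.
\end{proof}

\subsection{A Foias--Prodi estimate for weak solutions}

We now show that the relative energy contracts as soon as finitely many divergence free modes of $j$ are small at the initial time.

\begin{Proposition}\label{PropFP}
For every $M$ there are $N\ge1$, $\delta\in(0,1)$, $q<1$ and $C_*$ with the following property. Let $X$ be a weak solution and $Z$ a reference flow of size $M$ on $[0,1]$, such that
\begin{equation}\label{small}
\eps+\|\sigma(t)\|_3+\|QU(t)\|_3\le\delta,\qquad t\in[0,1].
\end{equation}
If $E(0)\le e\le\delta^2$ and $|\Pi_Nj(0)|_2\le\delta e^{1/2}$, then
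$$E(1)\le q\,e+C_*\chi\eps^2 .$$
\end{Proposition}

\begin{proof}
We use an intermediate frequency $L$, which will be fixed before $N$ and $\delta$. The constants $C$ depend on $M$, and $C_L$ on $M$ and $L$. Put $e_*=e+\chi\eps^2\le2\delta^2$ and $W=\Pi U$. By Lemma \ref{lemStab}, \eqref{ref} and \eqref{small},
\begin{equation}\label{pre}
\bar E+I\le Ce_*,\qquad |g|_\infty+|QU|_\infty+|\nabla QU|_\infty+\eps\|\partial_tW\|_1\le C\delta .
\end{equation}

\noindent{\it Step 1: the low divergence free modes.} We claim that
\begin{equation}\label{low}
|\Pi_Lj(t)|_2\le C_L(\delta+N^{-1})\,e_*^{1/2},\qquad t\in[0,1].
\end{equation}
Fix $t$ and $\zeta\in H_L$ with $|\zeta|_2=1$. Solve on $[0,t]$ the backward linear problem
$$\partial_s\phi+W\cdot\nabla\phi-\sum_i\phi_i\nabla W_i+\nu\Delta\phi=\nabla f,\qquad \dv\phi=0,\qquad\phi(t)=\zeta .$$
Since $\|W\|_4\le M$, the energy estimate in $H^3$ gives $\|\phi\|_3+\|\partial_s\phi\|_1\le C_L$. Moreover $\nabla f=Q(W\cdot\nabla\phi-\sum_i\phi_i\nabla W_i)$. Taking $f$ of zero mean, we deduce $\|f\|_3\le C_L$ and $\eps\|\partial_sf\|_1\le C_L\delta$.

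We test \eqref{eqj} with $\phi$, by way of its Fourier truncations. The term $\nabla\Theta$ disappears, and
\begin{align*}
\frac d{ds}\int j\cdot\phi={}&\int j\cdot\nabla f+\int j\cdot\Big((w+QU)\cdot\nabla\phi-\sum_i\phi_i\nabla(QU)_i\Big)\\
&+\nu\int(1-\rho)\,w\cdot\Delta\phi+\int\theta\,(g+\eps\nabla P)\cdot\phi .
\end{align*}
In the last term we used that $r=1$ when $P\ne0$. By \eqref{grad}, the time integral of the first term is at most $C_L\delta e_*^{1/2}$. By \eqref{basic} and \eqref{pre}, the others are at most
$$C_L\big(E+\delta E^{1/2}+\eps|\nabla w|_2\big),$$
and the time integral of this is also at most $C_L\delta e_*^{1/2}$. At the initial time,
$$\Big|\int j(0)\cdot\phi(0)\Big|\le|\Pi_Nj(0)|_2|\phi(0)|_2+|j(0)|_1|(I-P_N)\phi(0)|_\infty\le C_L(\delta+N^{-1})e^{1/2},$$
because $|(I-P_N)\phi|_\infty\le CN^{-1}\|\phi\|_3$. This proves \eqref{low}.

\smallskip
\noindent{\it Step 2: the low acoustic modes.} Set $z=QP_Lj$, $\theta_L=P_L\theta$ and
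$$\mathcal B(v)=\int v\cdot(v\cdot\nabla W).$$
Since $z$ is a gradient and $\dv W=0$, an integration by parts gives $\mathcal B(z)=-\int(W\cdot z)\dv z$. We project \eqref{eqth} and \eqref{eqj}. The operator $P_L$ maps $L^1$ into every Sobolev space, so \eqref{basic} gives
$$\eps\partial_t\theta_L+\dv z=f_1,\qquad \eps\partial_tz+\nabla\theta_L=f_2,$$
with
$$|f_1|_2+|f_2|_2\le C_L\eps\big(E^{1/2}+|\nabla w|_2+\chi\big),\qquad |z|_2+|\theta_L|_2\le C_LE^{1/2}.$$
Now $\int\theta_LW\cdot\nabla\theta_L=0$. Therefore
$$\eps\frac d{dt}\int\theta_L\,W\cdot z=\mathcal B(z)+\int\big(f_1\,W\cdot z+\theta_L\,W\cdot f_2+\eps\theta_L\,\partial_tW\cdot z\big).$$
Integrating and using \eqref{pre}, we obtain for all $s\le t$
\begin{equation}\label{acoustic}
\Big|\int_s^t\mathcal B(z)\Big|\le C_L\big(\delta e_*+\chi\eps e_*^{1/2}\big).
\end{equation}

\noindent{\it Step 3: the stretching term.} By \eqref{basic} and \eqref{pre},
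$$\Big|\int\rho\,w\cdot(w\cdot\nabla U)-\mathcal B(w)\Big|\le C\delta E+C\eps|\nabla w|_2^2 .$$
From $w-z=(I-P_L)w+P_L((1-\rho)w)+\Pi_Lj$ we get
$$|w-z|_2\le(L^{-1}+C_L\eps)|\nabla w|_2+|\Pi_Lj|_2 .$$
Also,
$$|\mathcal B(w)-\mathcal B(z)|\le C|w-z|_2(|w|_2+|w-z|_2)\le\frac\nu4|\nabla w|_2^2+C'|w-z|_2^2 .$$
We now fix $L=L(M)$ such that $3C'L^{-2}\le\nu/4$. We insert these three bounds in \eqref{REI}, together with \eqref{low}, \eqref{acoustic}, \eqref{Pterm} and $|\dv U|_\infty\le C\delta$. For $s=0$ and for almost every $s$, the result is
\begin{equation}\label{almost}
E(1)+\frac\nu2\int_s^1|\nabla w|_2^2\le E(s)+C\mathcal R,\qquad \mathcal R=(\delta+N^{-1})e_*+\chi\eps e_*^{1/2}.
\end{equation}

\noindent{\it Step 4: contraction.} With $s=0$, \eqref{almost} gives $\nu I/2\le e-E(1)+C\mathcal R$. We average \eqref{almost} over $s$ and apply Lemma \ref{lemPress}(1):
$$E(1)\le CI+C\mathcal R\le C_1(e-E(1))+C_2\mathcal R .$$
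Here $C_1,C_2$ depend only on $M$. Since $\chi\eps e_*^{1/2}\le\delta e_*+\delta^{-1}\chi\eps^2$, we can choose $\delta$ and $N$ so that $C_2\mathcal R\le e/2+C_*\chi\eps^2$ for some $C_*=C_*(M)$. The proposition follows with $q=(C_1+\frac12)/(C_1+1)$.
\end{proof}

\subsection{The auxiliary strong solution}

We construct a compact set of regular states which is invariant under the kicked dynamics. We begin with the highest derivatives.

\begin{Lemma}\label{lemH4}
For every $\Lambda$ there is $K_\Lambda$ such that the following holds for $\eps$ small, depending on $\Lambda$. If a strong solution of \eqref{CNS} satisfies $\|Z\|_3\le\Lambda$ and $\eps\|\sigma\|_4\le1$ on $[0,T]$, then
$$\|Z(t)\|_4\le2e^{-2t}\|Z(0)\|_4+K_\Lambda,\qquad t\le T .$$
\end{Lemma}

\begin{proof}
Here the constants depend on $\Lambda$. The equations are
$$\partial_t\sigma+U\cdot\nabla\sigma+\eps^{-1}r\dv U=0,\qquad \partial_tU+U\cdot\nabla U+\eps^{-1}r^{\gamma-2}\nabla\sigma=r^{-1}\Lv U .$$
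We differentiate
$$Y_0=\int r^{\gamma-2}|\nabla^4\sigma|^2+r|\nabla^4U|^2$$
in time, after the usual mollification. The leading singular terms combine into $-2\eps^{-1}\int r^{\gamma-1}\dv(\nabla^4\sigma\,\nabla^4U)$. This is at most $C\|Z\|_4^2$, since $|\nabla r|_\infty\le C\eps$. The transport terms and the derivatives of the weights obey the same bound, because $(\partial_t+U\cdot\nabla)r=-r\dv U$.

For the commutators we use Moser's inequalities (see \cite{KM}):
$$|[\nabla^4,f]v|_2\le C\big(|\nabla f|_\infty|\nabla^3v|_2+|\nabla^4f|_2|v|_\infty\big),\qquad |\nabla^4F(r)|_2\le C_F\,\eps\|\sigma\|_4 ,$$
where $F$ is smooth. The commutators from the first order terms, including their factors $\eps^{-1}$, are then at most $C\|Z\|_4$ in $L^2$. As $\eps\|\sigma\|_4\le1$, we also have $|[\nabla^4,r^{-1}]\Lv U|_2\le C\|U\|_5$. Hence
$$Y_0'+\nu\|U\|_5^2\le C_1\|Z\|_4^2 .$$
Next, let $J=\int\nabla^3U\cdot\nabla(\nabla^3\sigma)$. Since $H^3$ is an algebra, the equations give
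$$\eps J'\le-\|\sigma\|_4^2+C\|U\|_4^2+C\eps\big(\|\sigma\|_4^2+\|U\|_5^2\big).$$
Put $Y=Y_0+(C_1+7)\eps J$. For small $\eps$, $\frac23\|Z\|_4^2\le Y\le\frac32\|Z\|_4^2$. Using $\|U\|_4^2\le\Lambda\|U\|_5$, we find $Y'+6\|Z\|_4^2\le C$. So $Y'+4Y\le C$, which proves the lemma.
\end{proof}

We now choose the constants, in order. By {\bf H2} and the standard regularity theory for solutions of \eqref{INS} bounded in $H^1$ (see \cite{CF}), there are $K_1$ and a nondecreasing function $F$ such that $\|V_0\|_1\le K_0+B$ implies
$$\|V(1)\|_4\le K_1-1,\qquad \sup_{[0,1]}\|V\|_k\le F(\|V_0\|_k),\quad k=3,4 .$$
Set
$$\Lambda=F(K_1+B)+1,\qquad K_2=\max(K_1,B+2K_\Lambda).$$
Take $M\ge2(K_2+B)+K_\Lambda+1$ so large that each such $V$ with $\|V_0\|_4\le K_2+B$ is a reference flow of size $M$. This is possible because $-\Delta P=\dv\dv(V\otimes V)$. Let $N,\delta,q,C_*$ be given by Proposition \ref{PropFP}. This $N$ is the one in Theorem \ref{ThMain}. Finally, put $K_3=4C_*/(1-q)$ and
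$$\A=\big\{Z:\ \|\Pi U\|_1\le K_0,\ \ \|\Pi U\|_3\le K_1,\ \ \|Z\|_4\le K_2,\ \ \|(\sigma,QU)\|_0^2\le K_3\eps^2\big\}.$$
This set is compact in $L^2$.

\begin{Proposition}\label{PropA}
Let $\eps$ be small, let $Z_*\in\A$, and let $\eta$ be divergence free with $\|\eta\|_4\le B$. The strong solution $Z$ of \eqref{CNS} starting at $Z_*+(0,\eta)$ exists on $[0,1]$, is a reference flow of size $M$, and satisfies \eqref{small}. Moreover $\Phi(Z_*,\eta):=Z(1)$ belongs to $\A$, and $\Phi$ is continuous for the $L^2$ topologies.
\end{Proposition}

\begin{proof}
Let $V$ solve \eqref{INS} with $V(0)=\Pi U(0)$. We regard $Z$ as a weak solution and $(0,V)$ as a reference flow of type $\chi=1$. Their relative energy satisfies
\begin{equation}\label{equiv}
E=\tfrac12\big(1+O(\eps)\big)\|(\sigma,U-V)\|_0^2\quad\text{as long as }\|Z\|_4\le M .
\end{equation}
In particular $E(0)\le e:=\frac12(1+C\eps)K_3\eps^2$.

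Consider an interval $[0,T]$, $0\le T\le1$, on which $Z$ exists and $\|Z\|_4\le M$. Lemma \ref{lemStab} gives $\|(\sigma,U-V)\|_0\le C\eps$ there. By interpolation,
\begin{equation}\label{close}
\|(\sigma,U-V)\|_3\le C\eps^{1/4}.
\end{equation}
For small $\eps$ it follows that $\|Z\|_3\le\Lambda$, $\eps\|\sigma\|_4\le1$ and $r\in[1/2,2]$. Lemma \ref{lemH4} then improves the assumed bound to $\|Z\|_4\le M-1$. By continuation, $Z$ exists on $[0,1]$ and these estimates hold throughout. Condition \eqref{small} follows from \eqref{close}.

At time $1$, \eqref{close} and {\bf H2} give
$$\|\Pi U\|_1\le e^{-\nu/2}(K_0+B)+1=K_0,\qquad \|\Pi U\|_3\le K_1 ,$$
while Lemma \ref{lemH4} gives $\|Z\|_4\le\frac12(K_2+B)+K_\Lambda\le K_2$. For the last condition in $\A$, observe that $j(0)=(1+\eps\sigma(0))\,QU(0)$. Hence $|\Pi_Nj(0)|_2\le C\eps e^{1/2}\le\delta e^{1/2}$. By Proposition \ref{PropFP} and \eqref{equiv},
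$$\|(\sigma,QU)(1)\|_0^2\le(1+C\eps)(qK_3+2C_*)\eps^2\le K_3\eps^2 .$$
Thus $Z(1)\in\A$. Continuity follows from Lemma \ref{lemStab} with $\chi=0$, applied to two such solutions.
\end{proof}

We also need the incompressible analogue. Let
$$\A_0=\{(0,V):\ \dv V=0,\ \|V\|_1\le K_0,\ \|V\|_4\le K_1\}\subset\A ,$$
and let $\Phi_0(V,\eta)$ be the value at time $1$ of the solution of \eqref{INS} starting at $V+\eta$. The map $\Phi_0$ is continuous on $\A_0$ and sends the ball $\|V\|_1\le K_0$ into $\A_0$. By the Krylov--Bogolyubov argument, $\Phi$ has a stationary measure $\mu_\eps$ on $\A$, and $\Phi_0$ has one on $\A_0$. This proves assertion (1) of Theorem \ref{ThMain}.

\subsection{Conclusion}

Let $(X_k)$ be a random solution with $\En(X_0)\le K$. We check the assumptions of Theorem \ref{ThCrt} with $D(X,Z)=\En(X|Z)^{1/2}$, both for $(\A,\Phi)$, where $\chi=0$, and for $(\A_0,\Phi_0)$, where $\chi=1$.

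\smallskip
\noindent{\it Verification of {\bf A1}.} Put $y_k=\En(X_k)^{1/2}$. Since $\int\rho=1$, a kick $\eta$ increases $\En^{1/2}$ by at most $|\eta|_\infty\le CB$. As $2\alpha<1$, the loss in Lemma \ref{lemLyap} tends to infinity with $y$. Hence there is $R_0$, independent of $\eps$ and $K$, such that
$$y_{k+1}\le\max(R_0,y_k-1).$$
So $y_k\le R_0$ for $k\ge k_0=\lceil K^{1/2}\rceil$. We take $k_0$ as the new origin of time. Then {\bf A1} follows from \eqref{tri}.

\smallskip
\noindent{\it Verification of {\bf A2}.} Let $e=\En(X|Z)\le\delta^2$ with $Z\in\A$. By \eqref{basic}, $|\rho-1|_1\le C\eps$. For small $\eps$ we therefore have $\int\rho|\xi|^2\ge\frac12|\xi|_2^2$ on the finite dimensional space $H_N$. Let $\xi=\xi(X,Z)$ be the orthogonal projection of $w=j/\rho$ on $H_N$ in $L^2(\rho\,dx)$. Then
$$|\xi|_2\le2e^{1/2},\qquad \int\rho|w-\xi|^2\le\int\rho|w|^2,\qquad \Pi_N\big(\rho(w-\xi)\big)=0 .$$
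By {\bf H1}, $\|\ell_\xi-\ell\|_{var}\le Ce^{1/2}$. Suppose that $X$ receives the kick $\eta$ and $Z$ the kick $\eta+\xi\in\operatorname{supp}\ell$. The densities are unchanged and $w$ becomes $w-\xi$. The flow issued from the kicked state $Z$ is a reference flow of size $M$ satisfying \eqref{small}; for $\chi=0$ this is Proposition \ref{PropA}. Proposition \ref{PropFP} now gives {\bf A2}, with contraction factor $q^{1/2}$ and $\beta=C_*^{1/2}\chi\eps$.

\smallskip
\noindent{\it Verification of {\bf A3}.} The energies are now bounded, so Lemma \ref{lemLyap} gives
$$y_{k+1}\le(1-c_1)(y_k+|\eta_{k+1}|_\infty)$$
with $c_1>0$ independent of $\eps$. The same inequality holds along $\Phi$ and, by the energy balance for \eqref{INS}, along $\Phi_0$. Take $\Gamma=\{\|\eta\|_4\le\kappa\}$, which has positive measure by {\bf H0}. For $l$ large and $\kappa$ small, both $\En(X_{k+l})$ and $\En(z')$ are as small as we wish. Since $\|z'\|_2^2\le\|z'\|_0\|z'\|_4\le C\En(z')^{1/2}$, {\bf A3} follows from \eqref{tri}.

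\smallskip
We apply Theorem \ref{ThCrt} with the initial law $\mu_\eps$, and then with $\mu_0$. By \eqref{La} and {\bf A1}, $\operatorname{dist}(X_k,Z_k)\le CD(X_k,Z_k)$. In the original time variable, we obtain stationary chains $(Z_k)$ and $(Z_k^0)$, of laws $\mu_\eps$ and $\mu_0$, such that for $k\ge k_0$
\begin{equation}\label{final}
\E\operatorname{dist}(X_k,Z_k)\le Ce^{-c(k-k_0)},\qquad \E\operatorname{dist}(X_k,Z_k^0)\le C\big(e^{-c(k-k_0)}+\eps\big).
\end{equation}
The constants are independent of $\eps$ and $K$. The first bound gives (2). Letting $k\to\infty$ in both gives (4).

By (2), $\mu_\eps$ is the only stationary measure of $\Phi$ on $\A$, so the stationary chain $(Z_k)$ is ergodic. The first bound in \eqref{final} is summable, hence $\operatorname{dist}(X_k,Z_k)\to0$ almost surely. Birkhoff's theorem for $(Z_k)$ then gives the convergence of the time averages of $f(X_k)$. Finally, a general random solution remains a random solution when conditioned on the event $\{\En(X_0)\le K\}\in\F_0$. Letting $K\to\infty$ proves (3). The proof of Theorem \ref{ThMain} is complete. \qed

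\section{Three-dimensional flows in a thin box}

In dimension three it remains to check {\bf H2}. For thin domains this follows from a well-known argument; see \cite{RS} and \cite{TZ}. The weak solutions are still fully three-dimensional and of arbitrary energy.

\begin{Theorem}\label{ThThin}
Let $d=3$ and $\gamma>5/3$. For all $\nu,B>0$ there is $h_0>0$ such that {\bf H2} holds whenever $h\le h_0$, $1/h\in\mathbb N^*$. Consequently, under {\bf H0} and {\bf H1}, all the conclusions of Theorem \ref{ThMain} hold in the box $(0,\pi)^2\times(0,\pi h)$, with $N$ and $\eps_0$ independent of $h$.
\end{Theorem}

\begin{proof}
A local strong solution of \eqref{INS} satisfies
$$\frac12\frac d{dt}\|V\|_1^2+\nu\|V\|_2^2=-\sum_{i,k,l}\int\partial_kV_i\,\partial_iV_l\,\partial_kV_l .$$
Write $V=\bar V+V'$, where $\bar V$ is the average in $x_3$. By parity $\bar V_3=0$, so $\bar V$ is a planar divergence free field. The part of the right-hand side which is cubic in $\bar V$ therefore vanishes, as in dimension two. The part linear in $V'$ vanishes after integration in $x_3$.

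All frequencies of $V'$ are at least $1/h$. By Ladyzhenskaya's inequality on $\T$, the remaining terms are bounded by
$$C\|V\|_1|\nabla V'|_4^2\le C\|V\|_1\|V'\|_1^{1/2}\|V'\|_2^{3/2}\le Ch^{1/2}\|V\|_1\|V\|_2^2 ,$$
with an absolute constant $C$. Choose $h_0$ such that $Ch_0^{1/2}(K_0+B+1)\le\nu/2$. If $\|V_0\|_1\le K_0+B$, a continuity argument gives $\frac d{dt}\|V\|_1^2\le-\nu\|V\|_1^2$. The solution is thus global, and {\bf H2} holds.

Every estimate used to choose $N$ and $\eps_0$ in Section 3 was made on the fixed torus $\T$. These two constants are therefore independent of $h$.
\end{proof}

\end{document}
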